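\documentclass[a4paper]{amsart}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{fullpage}

\newcommand{\BD}{{\mathbb D}}\newcommand{\BE}{{\mathbb E}}
\newcommand{\BF}{{\mathbb F}}\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CB}{{\mathcal B}}\newcommand{\CF}{{\mathcal F}}
\newcommand{\CK}{{\mathcal K}}\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}\newcommand{\fX}{{\mathfrak X}}
\newcommand{\RT}{{\mathrm T}}
\newcommand{\Cl}{{\mathrm{Cl}}}\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\Herm}{{\mathrm{Herm}}}\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\End}{{\mathrm{End}}}\newcommand{\gr}{{\mathrm{gr}}}
\newcommand{\Alt}{{\mathrm{Alt}}}\newcommand{\Mat}{{\mathrm{Mat}}}
\newcommand{\ex}{{\mathbf e}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\res}{res}
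\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\corank}{corank}
\renewcommand{\mod}{\ \mathrm{mod}\ }
\newcommand{\matrixx}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\lrdd}[2]{\left[\frac{#1}{#2}\right]}
\newcommand{\s}{\medskip\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Joint distribution of $2^\infty$-Selmer groups of tiling number elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tiling number problem is governed by the elliptic curves $E^{(\pm n)}:\pm ny^2=x(x-1)(x+3)$. Feng, Liu, Pan and Tian found how often their $2$-Selmer groups are minimal, and related this to the $4$-rank of $\Cl(\BQ(\sqrt{-n}))$. We determine, in natural density and in every residue class modulo $24$, the joint distribution of the whole groups $\Sel_{2^\infty}(E^{(n)})$, $\Sel_{2^\infty}(E^{(-n)})$ and $2\Cl(\BQ(\sqrt{-n}))[2^\infty]$.

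More generally, we treat the simultaneous quadratic twists of any finite collection of imaginary quadratic fields and elliptic curves over $\BQ$ with full rational $2$-torsion. The joint distribution is given by one random Hermitian matrix over a $2$-adic order. For a single such curve, the $2^k$-Selmer ranks have the transition probabilities of Bhargava-Kane-Lenstra-Poonen-Rains if and only if the curve has no rational cyclic subgroup of order $8$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

The {\em tiling number} problem asks for which $n$ an equilateral triangle can be cut into congruent triangles whose number is $n$ times a square. For square-free $n>3$, Laczkovich \cite{Lac} reduced it to the existence of a rational point of infinite order on one of the two curves
$$E^{(\pm n)}:\ \pm ny^2=x(x-1)(x+3).$$
To a positive square-free integer $n$ we attach the three groups
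$$\Gamma^0(n):=2\Cl(\BQ(\sqrt{-n}))[2^\infty],\qquad
\Gamma^\pm(n):=\Sel_{2^\infty}(E^{(\pm n)}/\BQ).$$
For $n\equiv3\mod24$, Feng, Liu, Pan and Tian \cite[Theorem A]{FLPT} proved that these groups vanish together, that they do so exactly when the analytic Sha is odd, and that this has density $\delta:=\prod_{i\ge1}(1-2^{-i})$ in the limit of many prime factors.

Much has been added since. Pan-Tian \cite{PT} and Smith \cite{Sm3} found the distributions of $\Gamma^+[2]$ and of $\Gamma^-[2]$, and Smith \cite{Sm3} showed that $\Gamma^\pm$ has corank at most $1$ for almost all $n$. The rank zero $2$-converse is the subject of \cite{BT}, and the $2$-part of the BSD formula in corank at most $1$ has been announced in \cite{OA}; see \cite{Dia} for the density of tiling numbers. The distribution of $\Gamma^0$ is due to Smith \cite{Sm1} \cite{Sm2}. However, his theorem on the whole $2^\infty$-Selmer group excludes the curves with full rational $2$-torsion and a rational cyclic subgroup of order $4$, and $E^{(\pm n)}$ are such curves. To our knowledge, neither the distribution of $\Gamma^\pm$ nor the joint distribution of the three groups was known.

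To describe the answer, let $k\geq2$ and $J^0:=\{1,\dots,k\}$. Define $J^\pm\subset\{1,\dots,k+3\}$ by changing $J^0$ as follows.
\begin{itemize}
\item $J^+$: add $k+1$ if $n\equiv1,2\mod4$; add $k+2$ if $n\equiv1\mod8$; remove $1$ if $n\equiv2\mod3$.
\item $J^-$: add $k+1$ if $n\equiv1\mod4$; add $k+3$ if $n\equiv1\mod3$; remove $2$ if $n\equiv7\mod8$.
\end{itemize}
Choose a uniformly random $k\times(k+3)$ matrix over $\BF_2$. Let $B^0,B^+,B^-$ be independent Haar random lifts to $\BZ_2$ of its submatrices with columns $J^0,J^+,J^-$. Let $A^\pm,C^\pm$ be further independent Haar random alternating matrices over $\BZ_2$. Our main result is

\s{\bf Theorem A}. {\em Let $n$ run over the positive square-free integers in any fixed residue class modulo $24$. Then $(\Gamma^0(n),\Gamma^+(n),\Gamma^-(n))$ has a limit distribution. It is the limit, as $k\to\infty$, of the joint distribution of the kernels of
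$$B^0,\qquad\matrixx{2A^+}{B^+}{-(B^+)^\RT}{C^+},\qquad\matrixx{C^-}{B^-}{-(B^-)^\RT}{2A^-}$$
acting on vectors with entries in $\BQ_2/\BZ_2$.}

\smallskip

The densities in Theorems A, B and C of \cite{FLPT} concern the events that some of these kernels are zero. For $n\equiv3\mod24$ we have $J^0=J^+=J^-$, and the three groups become independent once the $4$-rank of the class group is given. For example, for $a,b,c\geq1$, the $n\equiv3\mod24$ with
$$\Gamma^0(n)\cong\BZ/2^a\BZ,\qquad\Gamma^+(n)\cong(\BZ/2^b\BZ)^2,\qquad\Gamma^-(n)\cong(\BZ/2^c\BZ)^2$$
have density $2^{1-a-b-c}\delta$. Corollary \ref{orders} gives the joint distribution of the three orders. Granting \cite{OA}, this also gives the distribution of the $2$-adic valuations of the ternary representation numbers of \cite{FLPT} (Remark \ref{ternary}). None of our theorems depends on \cite{OA}.

Theorem A is a case of a result in which isogenies and congruences between the curves are unrestricted.

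\s{\bf Theorem B}. {\em Let $E_i$ be finitely many elliptic curves over $\BQ$ with full rational $2$-torsion, and $d_j$ finitely many square-free integers. Let $\fX$ be a $\Sigma$-equivalence class on which all $d_jn$ are negative. Then the tuple
$$\big(\Sel_{2^\infty}(E_i^{(n)}/\BQ)\big)_i,\qquad\big(2\Cl(\BQ(\sqrt{d_jn}))[2^\infty]\big)_j\qquad(n\in\fX)$$
has a limit distribution. It is the limit, as $\nu\to\infty$, of the joint distribution of the kernels $\CK_M(H)$ of \eqref{kernel}, where $H$ is a Haar random Hermitian $\nu\times\nu$ matrix over the order $R$ of \eqref{order}.}

\smallskip

Here are two more consequences.

\s{\bf Theorem C}. {\em Let $E_1/\BQ$ be an elliptic curve with full rational $2$-torsion and $\fX$ a $\Sigma$-equivalence class. In the limit distribution of $\Sel_{2^\infty}(E_1^{(n)}/\BQ)$, the sequence $\rk_2,\rk_3,\dots$ is a Markov chain with transition probabilities $P^\Alt$. The same holds for $\rk_1,\rk_2,\dots$ if and only if $E_1$ has no rational cyclic subgroup of order $8$.}

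\s{\bf Theorem D}. {\em If the $d_j$ in Theorem B are distinct, then the groups $2\Cl(\BQ(\sqrt{d_jn}))[2^\infty]$ are independent in the limit, and each has the Cohen-Lenstra distribution.}

\smallskip

The chain in Theorem C is that of \cite{BKLPR}. Smith \cite{Sm1} \cite{Sm2} obtained it when there is no rational cyclic subgroup of order $4$. Xu and Zhu \cite{XZ} proved the independence of the $4$-ranks for two fields, as the first layer of a conjectured joint distribution. Unlike \cite{Sm2}, we obtain no error term and do not treat curves without full rational $2$-torsion.

In \S\ref{s:matrix} we express all the groups through one Hermitian matrix. Its $2$-adic digits are controlled by the character sums of \S\ref{s:sums}, and \S\ref{s:comparison} compares it with a random matrix. The four theorems are proved in \S\ref{s:markov}.

Several ideas are borrowed. Matrices of Fox derivatives attached to Koch's presentation \cite{Koch} occur in Morishita's work on class groups \cite{Mor}, and the relation \eqref{product} imitates the relation satisfied by the longitudes of a braid. Boxes, differences along cubes of twists, and the governing fields of Proposition \ref{key} come from Smith \cite{Sm1}. Adding primes to mix a R\'edei matrix is Swinnerton-Dyer's method \cite{SD}. Repeated Cauchy-Schwarz is also applied to higher pairings, in specially constructed families of cubic twists, in \cite{Cub}. The two points that make our argument work are the use of the order $R$ and the random choice of lifts of Frobenius elements in Proposition \ref{key}. We do not use Smith's distribution theorems.

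\s{\bf Notations}. The letter $\Sigma$ denotes a finite set of places containing $2,\infty$, the bad primes of the $E_i$ and the primes dividing the $d_j$, and $s:=\#\Sigma$. Square-free integers are $\Sigma$-equivalent if their ratio is a square at every place of $\Sigma$. A tuple of groups depending on $n\in\fX$ has a {\em limit distribution} if every tuple of isomorphism classes occurs with a natural density in $\fX$, ordered by $|n|$, and these densities sum to $1$. Distances between distributions are in total variation.

Put $\BD:=\BQ_2/\BZ_2$ and $\rk_k\Gamma:=\dim_{\BF_2}2^{k-1}(\Gamma[2^k])$. Let $P^\Mat(j\mid m)$, resp.~$P^\Alt(j\mid m)$, be the probability that a uniformly random, resp.~uniformly random alternating, $m\times m$ matrix over $\BF_2$ has corank $j$. We write $\kappa$ for the $2$-adic cyclotomic character, $\chi_d$ for the character of $\BQ(\sqrt d)$, $p^*:=(-1)^{(p-1)/2}p$, $\lrdd dp\in\BF_2$ for the additive Legendre symbol, and $\ex(x):=e^{2\pi ix}$. The letter $\varepsilon$ denotes positive constants.

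\section{Selmer groups and Hermitian matrices}
\label{s:matrix}

Fix the data of Theorem B. Put
$$\CO:=\prod_i\End_{\BZ_2}(T_2E_i)\times\prod_j(\BZ_2\times\BZ_2),\qquad
\rho:=\big((\rho_{E_i})_i,(\chi_{d_j},\kappa\chi_{d_j})_j\big):G_\BQ\to1+2\CO.$$
Let $*$ be the adjugate on the matrix factors and the swap on the others, so that $\rho^*\rho=\kappa$. Define
\begin{equation}\label{order}
\gamma(g):=\tfrac12(\rho(g)-1),\qquad R:=\BZ_2[\gamma(g):g\in G_\BQ]\subset\CO,\qquad\bar R:=R/2R.
\end{equation}
The ring $R$ is stable under $*$ and is unchanged by quadratic twists of $\rho$. The map $\gamma$ is additive modulo $2R$. Complex conjugation $\sigma_\infty$ gives an idempotent $e:=-\gamma(\sigma_\infty)$ with $e+e^*=1$. An element $t=t^*$ is central, so $t=te+(te)^*$. Hence
\begin{equation}\label{herm}
\Herm_\nu(R):=\{H\in M_\nu(R):H^*=H\}=\{P+P^*:P\in M_\nu(R)\}.
\end{equation}

Let $M$ run over the following $R$-modules: the $E_i[2^\infty]$, and for each $j$ the group $\BD$ with the action of the first coordinate of the $j$-th factor. Let $M_n$ be $M$ with the Galois action $\rho_n:=\chi_n\rho$. In the first case, $\Sel(M_n)$ is the usual Selmer group.

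In the second case put $K=\BQ(\sqrt{d_jn})$. Let $\Sel(M_n)$ consist of the classes which are unramified at the places split in $K$ and trivial at the others. Restriction to $K$ is injective, both globally and at the non-split places, because $\BD/2\BD=0$. Every unramified character $G_K\to\BD$ is a restriction, because the Hilbert class field has group $\Cl(K)\rtimes\langle\sigma_\infty\rangle$ over $\BQ$. Thus $\Sel(M_n)$ is the group of characters $\Cl(K)\to\BD$ which kill the ramified primes. These primes generate $\Cl(K)[2]$, so $\Sel(M_n)\cong2\Cl(K)[2^\infty]$.

In both cases all local conditions are divisible groups. At $p\notin\Sigma$ the condition is to be trivial if $p\mid n$, and unramified if $p\nmid n$.

Each $n\in\fX$ equals $d\prod_{p\mid n,\,p\notin\Sigma}p^*$, where $d$ depends only on $\fX$. Twisting the data by $d$, we assume $d=1$ until the end of \S\ref{s:comparison}.

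\subsection{A presentation of the Galois group}

Fix a decomposition group at each place $v$. Its maximal pro-$2$ quotient $G_v$ is the quotient of a free pro-$2$ group $F_v$ by one relator (see \cite{Koch} and \cite{Ser}):
$$w_\infty=\sigma_\infty^2,\qquad w_2=g_1^2g_2^4[g_2,g_3],\qquad
w_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}\quad(p\text{ odd}).$$
Here $F_v$ is free on the letters shown, $\tau_p$ generates inertia, and $\sigma_p$ is a Frobenius element. Also fix elements $\tau_\infty,\tau_2$ of the inertia group at $2$ which are dual to $\chi_{-1},\chi_2$.

For a finite set $S\supset\Sigma$, let $G$ be the Galois group of the maximal $2$-extension of $\BQ$ unramified outside $S$. The $\tau_v$, $v\in S$, are dual to the basis $\chi_{-1},\chi_2,\chi_{p^*}$ of $H^1(G,\BF_2)$. They give a minimal presentation $G=F/\CN$, with $F$ the free pro-$2$ group on the $\tau_v$. Order $S$ with $\Sigma$ first and the other primes increasing.

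\begin{lem}\label{presentation}
The maps $F_v\to G$ have lifts $F_v\to F$, with $\tau_p\mapsto\tau_p$ for odd $p$, such that the images of the $w_v$ generate $\CN$ as a closed normal subgroup and
\begin{equation}\label{product}
\prod_{v\in S}w_v^{u_v}=1\quad\text{in }F
\end{equation}
for some $u_v\in\BZ_2^\times$. The $u_v$ with $v\in\Sigma$ can be chosen independently of $S$.
\end{lem}

\begin{proof}
Put $\CN_1=\CN$, $\CN_{i+1}=\CN_i^2[\CN_i,F]$ and $\gr_i=\CN_i/\CN_{i+1}$. Start with any lifts satisfying $\tau_p\mapsto\tau_p$. Transgression identifies $\Hom(\gr_1,\BF_2)$ with $H^2(G,\BF_2)$. This group embeds in the Brauer group of $\BQ$, since the ring of $S$-integers is principal. The local invariant of $f\in\Hom(\gr_1,\BF_2)$ at $v\in S$ is $f(w_v)$. By the Hasse principle and reciprocity, the $w_v$ span $\gr_1$ and their product lies in $\CN_2$.

The group $F$ acts on $\CN_i/\CN_{i+2}$ through $\Hom(\gr_i,\gr_{i+1})$, which is elementary abelian. As $\CN\subset F^2[F,F]$, we get $[\CN,\CN_i]\subset\CN_{i+2}$. It follows that $q:x\mapsto x^2$ and $x\mapsto[x,g]$ are linear maps $\gr_i\to\gr_{i+1}$, that the latter is additive in $g$, and that it commutes with $q$. Consider the operators
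\begin{equation}\label{operators}
x\mapsto x^2[x,g_1],\qquad x\mapsto[x,g_3],\qquad x\mapsto[x,g_2],\qquad x\mapsto[x,\tau_p]\quad(p\text{ odd}).
\end{equation}
The elements $g_1,g_2,g_3,\tau_p$ generate $F$. By induction on $i$, the space $\gr_{i+1}$ is therefore spanned by the $w_v^{2^i}$ and the images of $\gr_i$ under \eqref{operators}.

Now multiply the lift of $g_1$, $g_2$, $g_3$ or $\sigma_p$ by $x\in\CN_i$. Modulo $\CN_{i+2}$, this multiplies the left side of \eqref{product} by the corresponding element of \eqref{operators}. Adding $2^i$ to $u_v$ multiplies it by $w_v^{2^i}$. So a solution modulo $\CN_{i+1}$ can be corrected to one modulo $\CN_{i+2}$, and the corrections converge.

Finally, killing $\tau_p$ turns a solution for $S\cup\{p\}$ into one for $S$. The possible $(u_v)_{v\in\Sigma}$ thus form a decreasing family of non-empty compact sets, which has a common point.
\end{proof}

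We fix these lifts, and use the same letters for elements of $F_v$ and their images in $F$.

\subsection{The Hermitian matrix}

Let $n=p_1^*\cdots p_{r+1}^*$, where $p_1<\dots<p_{r+1}$ lie in $S\setminus\Sigma$. Let $z_i\in\BF_2^\Sigma$ be the vector of exponents modulo $2$ of the $\tau_v$, $v\in\Sigma$, in $\sigma_{p_i}$. Its entries are the symbols of $-1$, $2$ and $\ell^*$ at $p_i$, for odd $\ell\in\Sigma$. Put
$$a_{ij}:=\lrdd{p_j^*}{p_i}\quad(i\neq j),\qquad a_{ii}:=\sum_{j\neq i}a_{ij},\qquad
\gamma(z):=\sum_{v\in\Sigma}z_v\gamma(\tau_v)\in\bar R.$$
The $\gamma(z)$ generate the ring $\bar R$. By quadratic reciprocity, $a_{ij}+a_{ji}$ is determined by $z_i,z_j$, and the condition $n\in\fX$ amounts to prescribing $z_1+\dots+z_{r+1}$.

We index vectors of length $s+r$ by $\Sigma\sqcup\{1,\dots,r\}$. Given a subgroup $Z_M\subset M^s\oplus M^s$ and $H\in\Herm_{s+r}(R)$, put
\begin{equation}\label{kernel}
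\CK_M(H):=\big\{v\in M^{s+r}:\ (v_\Sigma,(Hv)_\Sigma)\in Z_M,\ (Hv)_i=0\text{ for }1\le i\le r\big\}.
\end{equation}
Up to isomorphism, this group is unchanged by $H\mapsto g^*Hg$ if $g$ is invertible and $(gv)_\Sigma=v_\Sigma$ for all $v$. It is also unchanged by deleting an invertible orthogonal block whose indices lie outside $\Sigma$.

\begin{prop}\label{matrix}
There are divisible groups $Z_M$, depending only on $\fX$, and for each $n\in\fX$ as above a matrix $H=H(n)\in\Herm_{s+r}(R)$, with the following properties.
\begin{itemize}
\item[(i)] $\Sel(M_n)\cong\CK_M(H)$ for every $M$.
\item[(ii)] The $\Sigma\times\Sigma$ block of $H$ is zero modulo $2R$. There is a fixed function $h:\BF_2^\Sigma\to\bar R^s$ such that, for $v$ with entries in any $\bar R$-module and $1\le i\le r$,
$$(Hv)_i=\sum_{j\le r}a_{ij}v_j+\gamma(z_i)v_i+z_i\cdot v^\flat,\qquad v^\flat:=v_\Sigma+\sum_{j\le r}h(z_j)v_j.$$
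\item[(iii)] The corank of $Z_M$ is that of $M^s$. If $M=E_i[2^\infty]$, the Tate module of $Z_M$ is isotropic for the quadratic form $(\xi,\eta)\mapsto\sum_{v\in\Sigma}\langle\xi_v,\eta_v\rangle$ given by the Weil pairing.
\end{itemize}
\end{prop}

\begin{proof}
{\em Cocycles.} For $x$ in $M^{s+r}$ or $R^{s+r}$, let $c_x$ be the cocycle on $F$, for the action $\rho_n$, with values $x_v$ at $\tau_v$ ($v\in\Sigma$), $x_i$ at $\tau_{p_i}$ ($i\le r$), and $0$ at the other generators. Let $\res x$ be the list of its values at the $2s$ generators of the $F_v$, $v\in\Sigma$. Put $x_{r+1}=0$ and
\begin{equation}\label{y}
y_i:=u_{p_i}\Big(c_x(\sigma_{p_i})+\frac{\rho_n(\sigma_{p_i})-1}2\,x_i\Big)\qquad(1\le i\le r+1).
\end{equation}
These depend on $x$ through matrices over $R$. Since $\tau_{p_i}$ acts by $-1$, we have $c_x(w_{p_i}^{u_{p_i}})=2y_i$. Moreover, an $M$-valued $c_x$ is a coboundary on $F_{p_i}$ if and only if $y_i=0$. For the other $p\in S\setminus\Sigma$ we have $c_x(w_p)=0$.

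Let $Z_M\subset M^{2s}$ be the group of tuples of cocycles on the $G_v$, $v\in\Sigma$, which satisfy the local conditions. It is divisible. As $M_n[2]$ has trivial action, each Selmer class contains exactly one cocycle vanishing at $\tau_{p_{r+1}}$. So $\Sel(M_n)$ is the group of $x$ with $\res x\in Z_M$ and $y_1=\dots=y_{r+1}=0$.

The equation $y_{r+1}=0$ is redundant. Indeed, put $w_\Sigma=\prod_{v\in\Sigma}w_v^{u_v}$. The value of a cocycle at $w_\Sigma$ is $2\ell$, for an $R$-linear form $\ell$ in its values at the $2s$ local generators. Applying \eqref{product} with coefficients in $R$ gives $\sum y_i=-\ell(\res x)$. Since $2\ell$ kills the divisible group $Z_M$, so does $\ell$.

{\em A skew-Hermitian form.} Let $c,c'$ be $R$-valued cocycles on the free pro-$2$ product of some of the $F_v$. There is a function $\phi$, with arbitrary values on the generators, such that
$$g\longmapsto\begin{pmatrix}\kappa(g)&c(g)^*\rho_n(g)&\phi(g)\\0&\rho_n(g)&c'(g)\\0&0&1\end{pmatrix}$$
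is a homomorphism. Two choices differ by a cocycle for $\kappa$. Such cocycles vanish at each $w_v$: by Kummer theory $H^1(G_v,\BZ_2(1))$ surjects onto $H^1(G_v,\BF_2)$, so by Nakayama's lemma every $\kappa$-cocycle on $F_v$ comes from $G_v$. For a product $w$ of powers of the $w_v$, we may therefore define
$$[c,c']_w:=\phi(w)-\tfrac12c(w)^*c'(w).$$
This lies in $R$ because $c(w)\in2R$. It is the corner entry of the logarithm of the image of $w$. Hence $[c,c']_{w^u}=u[c,c']_w$ and
\begin{equation}\label{bch}
[c,c']_{ww'}=[c,c']_w+[c,c']_{w'}+\tfrac12\big(c(w)^*c'(w')-c(w')^*c'(w)\big).
\end{equation}
If $\phi'$ belongs to the pair $(c',c)$, then $\phi+\phi'^*-c^*c'$ is a $\kappa$-cocycle. So the sesquilinear form $[\ ,\ ]_w$ is skew-Hermitian. If $c'$ is the coboundary $\partial m:g\mapsto(\rho_n(g)-1)m$, we may take $\phi=c^*\rho_nm$, and so $[c,\partial m]_w=c(w)^*m$.

Take $c=c_x$, $c'=c_{x'}$ and $p=p_i$. Over $R[1/2]$, write $c=c_0-\partial(x_i/2)$ on $F_p$, so that $c_0(\tau_p)=0$; do the same for $c'$. For $(c_0,c_0')$ take $\phi(\sigma_p)=\phi(\tau_p)=0$. The identity $w_p\tau_p^p\sigma_p=\sigma_p\tau_p$ gives $\phi(w_p)=2c_0(\sigma_p)^*c_0'(\sigma_p)$, that is, $[c_0,c_0']_{w_p}=0$. Therefore
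$$[c,c']_{w_p^{u_p}}=x_i^*y_i'-y_i^*x_i'.$$
The primes $p\nmid n$ outside $\Sigma$ contribute $0$, as one sees by taking $\phi(\tau_p)=0$.

Let $\Omega$ be the form $[\ ,\ ]_{w_\Sigma}$ on $R^{2s}$; it depends only on $\fX$. Then \eqref{product} and \eqref{bch} give
\begin{equation}\label{isotropy}
\Omega(\res x,\res x')+\sum_{i\le r}(\tilde x_i^*y_i'-y_i^*\tilde x_i')=0,\qquad
\tilde x_i:=x_i-2\sum_{i<j\le r+1}y_j.
\end{equation}

{\em A hyperbolic basis.} Modulo $2R$ the actions are trivial. The relators then show that the Gram matrix of $\Omega$ has entries in $\BF_2$, and is a sum of blocks $(1)$ and $\smat{*}110$. Thus $\Omega$ is unimodular. A diagonal entry has the form $2t$ or $e-e^*+2t$ with $t^*=-t$. Hence the Gram matrix has the form $P-P^*$.

Fix one $n\in\fX$. The map $x\mapsto(x_\Sigma,\tilde x)$ is the identity modulo $2$, so it is invertible. Let $f_v=\res x$, where $x_\Sigma$ is the $v$-th unit vector and $\tilde x=0$. By \eqref{isotropy}, $\Omega(f_v,f_{v'})=0$. Modulo $2$ the $f_v$ are the localizations of $\chi_{-1},\chi_2,\chi_{\ell^*}$, which are linearly independent. Choose $f_v'$ with $\Omega(f_v,f'_{v'})=\delta_{vv'}$. Their Gram matrix has the form $P'-P'^*$, and replacing $f'$ by $f'+fP'$ makes it zero. From now on, for all $n$, we use the coordinates $(\xi,\eta)$ for the basis $(f,f')$, both on $R^{2s}$ and on $M^{2s}$. Then $\Omega=\xi^*\eta'-\eta^*\xi'$.

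{\em The matrix.} Write $\res x=(\xi,\eta)$, and define $X:x\mapsto(\xi,\tilde x_1,\dots,\tilde x_r)$ and $Y:x\mapsto(\eta,y_1,\dots,y_r)$. The localization of $\chi_{p_j^*}$ at $\Sigma$ is a function of $z_j$. So modulo $2$ we have $\tilde x_i=x_i$ and $\xi=x_\Sigma+\sum h(z_j)x_j$, for a fixed $h$. Thus $X$ is invertible, and \eqref{isotropy} says that
\begin{equation}\label{YX}
H:=YX^{-1}
\end{equation}
is Hermitian. This gives (i). For (ii), reduce \eqref{y} modulo $2$. The exponent of $\tau_{p_i}$ in $\sigma_{p_i}$ occurs in both terms and cancels, leaving $y_i=z_i\cdot x_\Sigma+\sum_ja_{ij}x_j+\gamma(z_i)x_i$. Also $\eta=0$ modulo $2$ if all $x_i$ vanish.

For (iii), let $M=\BD$. Each $v\in\Sigma$ contributes corank $1$, through the unramified characters if $v$ splits and through the coboundaries if not. For an elliptic curve the contributions are $1$ at $\infty$, $3$ at $2$, and $2$ at odd primes. On cocycles of the $G_v$ with values in $T_2E_i$, the form induced by $\Omega$ is $\sum u_v\phi(w_v)$, where $\phi$ is now formed with the Weil pairing. If the local cup product vanishes, then $\phi$ can be defined on $G_v$, so $\phi(w_v)=0$. The assertion follows because Kummer images are isotropic for the Tate pairing.
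\end{proof}

\section{Character sums}
\label{s:sums}

We use the following standard results.
\begin{itemize}
\item[(a)] (\cite[Lemma 4]{HB}) If $|\alpha_p|,|\beta_q|\le1$, then the sum of $\alpha_p\beta_q\left(\frac pq\right)$ over odd primes $x<p\le2x$, $y<q\le2y$ is $O(xy\min(x,y)^{-1/32})$.
\item[(b)] (\cite[Chapters 14, 20]{Dav}) At most one primitive real character of conductor at most $Q$ has an $L$-function with a real zero above $1-\varepsilon/\log Q$. We call its conductor {\em $Q$-exceptional}; it tends to infinity with $Q$. For the other non-trivial ones, $\sum_{p\le x}\chi(p)\ll x\exp(-\varepsilon\sqrt{\log x})$ when $\log x\geq(\log Q)^2$.
\item[(c)] (\cite[Theorem 1.3]{LO}) Let $L/\BQ$ be Galois, of bounded degree and absolute discriminant $d_L$. If $\log x\geq10[L:\BQ](\log d_L)^2$, the error in the Chebotarev theorem is $O(x^{\beta_0}+x\exp(-\varepsilon\sqrt{\log x}))$. The first term is present only if $\zeta_L$ has a simple real zero $\beta_0\geq1-(4\log d_L)^{-1}$. Such a zero belongs to a quadratic subfield of $L$ (\cite[Theorem 3]{St}).
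\end{itemize}

\subsection{Boxes and Legendre symbols}

Let $N\to\infty$, and let $S$ consist of $\Sigma$ and the primes up to $N$. Put $\lambda:=\log\log N$ and $m_0:=\lceil\sqrt\lambda\rceil$. Cut $(\exp(\lambda^4),\infty)$ into consecutive intervals of the form $(x,(1+\lambda^{-2})x]$.

A {\em box} is a product $\CB=P_1\times\dots\times P_{r+1}$ of distinct sets in increasing order. Each $P_i$ is either a single prime at most $\exp(\lambda^4)$ and outside $\Sigma$, called {\em small}, or the set of primes in one of the intervals. We identify $(p_i)\in\CB$ with $n=\prod p_i^*$. The box is {\em good} if
\begin{itemize}
\item $|n|\le N$ on $\CB$, and $\lambda/2\le r\le2\lambda$;
\item $P_i$ lies above $2\exp(\lambda^{12})$ for $i>m_0$, below $\exp((\log N)^{1/8})$ for $i\le r/10$, and above $\exp((\log N)^{2/5})$ for $i\geq r/2$;
\item the $\exp(\lambda^6)$-exceptional conductor does not divide $q_\CB$, defined as $8$ times the product of the small primes of $\CB$ and the primes of $\Sigma$.
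\end{itemize}

The good boxes are disjoint, and contain all but $o(N)$ of the $n\in\fX$ with $|n|\le N$. Indeed, two prime factors lie in one interval for at most $N\sum_P(\sum_{p\in P}1/p)^2=o(N)$ integers. A box with $r\le2\lambda$ which straddles $N$ has $|n|\geq N(1-O(1/\lambda))$. The average number of prime factors below $4\exp(\lambda^{12})$ is $O(\log\lambda)$. The remaining size conditions follow from Tur\'an's theorem, by which almost all integers have $(1+o(1))\log\log y$ prime factors below $y$, for $y\le N$ tending to infinity. The last condition fails for $o(N)$ integers by (b).

From now on $\CB$ is a good box, and all estimates are uniform in $\CB$.

\begin{lem}\label{symbols}
We have $\#(\CB\cap\fX)\sim2^{-s}\#\CB$. Let $n$ be uniform in $\CB\cap\fX$. Up to distance $o(1)$, the variables $z_j$ and $a_{ij}$ with $i\le j$ and $m_0<j\le r$ are uniform, independent of each other, and independent of those with $i\le j\le m_0$.
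\end{lem}

\begin{proof}
First let $n$ be uniform in $\CB$, and consider the $z_j$ and $a_{ij}$ with $i<j\le r+1$. Take a linear combination which involves a variable with $j>m_0$. We claim that its bias is $O(\exp(-\lambda^3))$.

If it involves some $a_{ij}$ with $j>m_0$ and $p_i$ not small, fix the other primes and use (a). Otherwise it depends on some $p_j$, $j>m_0$, through a non-trivial real character modulo $q_\CB\le\exp(\lambda^6)$, and we use (b).

There are $\exp(O(\lambda^2))$ combinations. By Fourier inversion, the variables with $j>m_0$ are therefore jointly uniform and independent of the rest, up to $o(1)$. Now the condition $n\in\fX$ determines $z_{r+1}$. For $i\le r$, we may replace the variable $a_{i,r+1}$ by $a_{ii}$.
\end{proof}

\subsection{Higher digits}

For $I\subset\{1,\dots,r+1\}$, an {\em $I$-cube} is a choice of $p_i,p_i'\in P_i$ for $i\in I$, and of $p_i\in P_i$ for $i\notin I$. For a function $f$ from $\CB$ to an abelian group, $\Delta f$ denotes the alternating sum of its values at the vertices. For $\Phi:\CB\to\BR/\BZ$, repeated use of Cauchy-Schwarz gives
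\begin{equation}\label{CS}
\big|\BE_{n\in\CB}\,\ex(\Phi(n))\big|^{2^{\#I}}\le\BE_{I\text{-cubes}}\,\ex(\Delta\Phi).
\end{equation}

Extend $\rho_n$ to $\BZ_2[[F]]$, and define $\varphi_i:F\to\BF_2$ by $(-1)^{\varphi_i}=\chi_{p_i^*}\chi_{p_i'^*}$. For fixed $\theta\in\BZ_2[[F]]$ we have
\begin{equation}\label{difference}
\Delta\rho_n(\theta)\equiv2^{\#I}\ell_I(\theta)\mod2^{\#I+1}R,
\end{equation}
where $\ell_I:\BZ_2[[F]]\to\BF_2$ is the linear extension of $g\mapsto\prod_{i\in I}\varphi_i(g)$. Indeed, for $\theta=g\in F$ the left side is $\pm\rho(g)\prod_{i\in I}(\chi_{p_i^*}(g)-\chi_{p_i'^*}(g))$.

Fix $k\geq1$. Call a function on $\CB$ {\em low} if $\Delta$ kills it on all $I$-cubes with $\#I=k+2$. By \eqref{difference}, the following are low, and so are tuples of them:
\begin{itemize}
\item[(L1)] any function of at most two of the $p_i$;
\item[(L2)] $\rho_n(\theta)\mod2^{k+1}$, where $\theta$ depends on at most one of the $p_i$;
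\item[(L3)] $\rho_n(\theta)\mod2^k$, where $\theta$ depends on at most two of the $p_i$.
\end{itemize}
The cocycle with value $1$ at $\tau_v$ and $0$ at the other generators is $g\mapsto\rho_n(\partial g/\partial\tau_v)$. Here the Fox derivative $\partial g/\partial\tau_v\in\BZ_2[[F]]$ does not depend on $n$. We write $c_j$ for this cocycle when $v=p_j$, and put $L_{ij}:=c_j(\sigma_{p_i})$.

\begin{prop}\label{key}
Let $I=I_0\sqcup\{\alpha,\beta\}$ with $\#I_0=k$, $I_0\cup\{\beta\}\subset(m_0,r/10]$ and $\alpha\in[r/2,r]$. For $i\neq j$ in $[1,r]$, let $\psi_{ij}:R/2^{k+1}R\to\BR/\BZ$ be additive. Assume that for distinct $i,j\in I$ we have $\psi_{ij}(2^k)\neq0$ exactly when $(i,j)=(\alpha,\beta)$. Let $\CF$ be a fibre of a low function $f$ with values in a group of order $\exp(O(\lambda^2))$. Then
$$\sum_{n\in\CF}\ex\Big(\sum_{i\neq j}\psi_{ij}(L_{ij})\Big)\ll\exp(-\lambda^3)\,\#\CB.$$
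\end{prop}

\begin{proof}
Let $\Phi=\sum\psi_{ij}(L_{ij})$. For each $p\in P_\alpha$ choose $g_p\in F$ and $\nu_p\in\CN$, and put $\tilde\sigma_p=g_p\sigma_p\nu_pg_p^{-1}$. Let $\tilde\Phi$ be $\Phi$ with $L_{\alpha\beta}$ replaced by $c_\beta(\tilde\sigma_{p_\alpha})$.

By Lemma \ref{presentation}, $\nu_p=\sum_v\theta_{p,v}w_v$ in $\CN/[\CN,\CN]$, with $\theta_{p,v}\in\BZ_2[[F]]$. For $p=p_\alpha$ the cocycle rule gives
$$c_\beta(\tilde\sigma_p)-L_{\alpha\beta}
=(1-\rho_n(\tilde\sigma_p))c_\beta(g_p)+(\rho_n(g_p)-1)L_{\alpha\beta}
+\sum_v\rho_n(g_p\sigma_p\theta_{p,v})c_\beta(w_v).$$
Only $v\in\Sigma$ and $v\mid n$ contribute to the sum. We have $c_\beta(w_{p_j})=2L_{j\beta}$ for $j\neq\beta$, and the other $c_\beta(w_v)$ lie in $2R$ and are of type (L2). So modulo $2^{k+1}$ the right side is determined by $O(r)$ functions of types (L2) and (L3).

Adjoin these functions to $f$. This divides $\CF$ into $\exp(O(\lambda))$ fibres of a low function, on each of which $\Phi-\tilde\Phi$ is constant. The indicator of such a fibre is an average of functions $\ex(\Psi)$ with $\Psi$ low. By \eqref{CS}, it suffices to find $g_p,\nu_p$ for which
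\begin{equation}\label{goal}
\BE_{I\text{-cubes}}\,\ex(\Delta\tilde\Phi)\ll\exp(-\lambda^4).
\end{equation}
We prove this on average, with all $g_p$ and $\nu_p$ independent and Haar random.

Discard the cubes with $p_i=p_i'$ for some $i\in I$. Also discard those in which some $p_i$ or $p_i'$, $i\in I$, is the largest prime factor of the $\exp((\log N)^{1/7})$-exceptional conductor. The proportion discarded is $O(\exp(-\lambda^4))$. Fix one of the other cubes.

Let $V=\BF_2^{I_0}$ and $W=\BF_2[V]\rtimes V$. Define a surjection $\omega:F\to W$ as follows. It sends $\tau_{p_\beta}$ and $\tau_{p_\beta'}$ to $1\in\BF_2[V]$. It sends $\tau_{p_i}$ and $\tau_{p_i'}$ to the $i$-th basis vector of $V$, for $i\in I_0$. It kills the other generators. Let $\vartheta:W\to\BF_2$ be the coefficient of $(1,\dots,1)\in V$ in the first component. Then
$$\vartheta\omega(g)=\ell_{I_0}\big(\partial g/\partial\tau_{p_\beta}+\partial g/\partial\tau_{p_\beta'}\big).$$
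By \eqref{difference}, $\Delta L_{ij}$ vanishes modulo $2^{k+1}$ unless $i,j\in I$, in which case it is $0$ or $2^k$. So only $(\alpha,\beta)$ contributes to $\Delta\tilde\Phi$, and
$$\ex(\Delta\tilde\Phi)=(-1)^{\vartheta\omega(\tilde\sigma_{p_\alpha})}(-1)^{\vartheta\omega(\tilde\sigma_{p'_\alpha})}.$$
The two factors are independent. Let $t(p)$ be the expectation of $(-1)^{\vartheta\omega(\tilde\sigma_p)}$. It remains to show that the average of $t(p)$ over $P_\alpha$ is $O(\exp(-\lambda^4))$.

The centre of the $2$-group $W$ has order $2$, and is generated by $\zeta=\sum_{v\in V}[v]$. Multiplication by $\zeta$ changes $\vartheta$ by $1$. If $\omega(\CN)\neq1$, this normal subgroup contains $\zeta$, and averaging over $\nu_p$ gives $t(p)=0$.

If $\omega(\CN)=1$, then $\omega$ cuts out a number field $L$ with Galois group $W$. Because of the average over $g_p$, the value $t(p)$ is a class function of the Frobenius of $p$ in $L$. This class function has mean zero, as it changes sign under $\zeta$. The field $L$ can ramify only at $2$, $\infty$ and the $2k+2$ primes used to define $\omega$. So $\log d_L\ll(\log N)^{1/8}$. The conductors of its quadratic subfields are products of those $2k+2$ primes, and hence are not exceptional. By (c), the average of $t(p)$ is $O(\exp(-\varepsilon(\log N)^{1/5}))$. This proves \eqref{goal}.
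\end{proof}

\section{Comparison with the random matrix}
\label{s:comparison}

Fix positive integers $K,b,t$. We take $n$ uniform in $\CB\cap\fX$ and put $H=H(n)$. In statements about $H\mod2$, we use the independent variables of Lemma \ref{symbols} and fix those with $j\le m_0$. This changes probabilities by $o(1)$.

\subsection{Generic vectors}

Let $m\in\{r-t,r\}$, and let $D$ be a fixed finite $\bar R$-module. We extend vectors $v\in D^{s+m}$ by zero. Let $W(v)$ be the $\BF_2$-span of the $v_i$ with $m_0<i\le m$. Call $v$ {\em generic} if
\begin{itemize}
\item $W(v)$ is an $\bar R$-submodule containing all entries of $v$, and
\item every element of $W(v)$ equals $v_i$ for at least $K$ indices $i$ in each of $(m_0,r/10]$ and $[r/2,m]$.
\end{itemize}

\begin{lem}\label{generic}
Uniformly for $w\in D^m$, the system $(Hv)_i=w_i$ $(1\le i\le m)$ has on average $O_D(1)$ solutions $v\in D^{s+m}$, and on average $O(e^{-\varepsilon r})$ non-generic solutions.
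\end{lem}

\begin{proof}
Use Proposition \ref{matrix}(ii), with $v^\flat$ as a variable in place of $v_\Sigma$. Fix $W=W(v)$, of dimension $d$. Given $v$, choose $d$ indices $j>m_0$ for which the $v_j$ form a basis of $W$. Consider the $a_{ij}$ with $j$ among these indices and $i$ not. They are uniform and independent, given the other variables. So, for these $i$, the equations hold independently, each with probability at most $1/\#W$.

Suppose first that $W$ is a submodule containing $v_1,\dots,v_{m_0}$ and the entries of $v^\flat$. Then it contains all entries of $v$. There are at most $\#W^{s+m}$ such vectors, and each is a solution with probability at most $\#W^{d-m}$. Only an exponentially small proportion of $W^{s+m}$ fails the second condition for genericity.

In the remaining case, fix $v^\flat$ and $v_1,\dots,v_{m_0}$, in one of $e^{o(r)}$ ways. For $i>m_0$ the $i$-th equation forces
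$$w_i+\gamma(z_i)v_i+z_i\cdot v^\flat+\sum_{j\le m_0}a_{ij}v_j\in W.$$
Modulo $W$, the left side is a polynomial of degree at most $2$ in $v_i\in W$, $z_i$ and $(a_{ij})_{j\le m_0}$. It is not constant, because the $\gamma(z)$ generate $\bar R$. So it vanishes with probability at most $3/4$, independently for different $i$. Summing over the $v_i$, the expected number of solutions is at most $\#W^d(3/4)^{m-m_0}$.
\end{proof}

Sum over $w$ and apply Markov's inequality. For a fixed constant $C_0$, the following then hold with probability $1-o(1)$.
\begin{itemize}
\item[(G1)] If $(Hv)_i=0$ for all but $C_0$ indices $i\in[1,m]$, then $v$ is generic.
\item[(G2)] For each $\phi\in D$, at most $2^me^{-\varepsilon r}$ non-generic $v$ satisfy $(Hv)_i\in\BF_2\phi$ for all but $C_0$ indices $i\in[1,m]$.
\end{itemize}

\subsection{Reduction to bounded size}

Let $J$ be the radical of $R$. The simple $R$-modules are the composition factors of $\CO/2\CO$. Those of dimension $2$ are among the $E_i[2]$, and on them $R$ acts through all of $M_2(\BF_2)$, since $e$ has rank one. No character $R\to\BF_2$ is fixed by $*$, since $e+e^*=1$. So $R/J$ is a product of copies of $M_2(\BF_2)$ with the adjugate and of $\BF_2\times\BF_2$ with the swap. Over these factors, a matrix $P+P^*$ of size $m$ amounts to an alternating matrix of size $2m$, resp.~an arbitrary matrix of size $m$, over $\BF_2$.

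\begin{prop}\label{schur}
Outside an event of probability $O(2^{-b})+o(1)$, with the first constant independent of $K$ and $t$, there is a matrix
$$H'=\matrixx QB{B^*}C\in\Herm_{s+b+t}(R),\qquad Q\in\Herm_{s+b}(R),$$
such that $\CK_M(H')\cong\Sel(M_n)$ for all $M$. Modulo $2^K$, and up to distance $o(1)$, the pair $(B,C)$ is uniform and independent of $Q$.
\end{prop}

\begin{proof}
{\em Construction.} Let $m=r-t$, and consider the block of $H$ on $[1,m]$. By Lemma \ref{generic}, with probability $1-O(2^{-b})$ its kernel on $D^m$ has dimension at most $b$ for every simple $D$. Over each factor of $R/J$, it then becomes invertible after deleting $b$ rows and $b$ columns, or $2b$ rows and the same columns in the alternating case.

Let $I\subset[1,m]$ collect the $O(b)$ indices involved. Invertible matrices lift from $R/J$ to $R$. We obtain a decomposition $R^m=U\oplus U'$ into free modules such that $U'$ has rank $b$, $U$ contains the unit vectors indexed outside $I$, and $H$ is unimodular on $U$. Choose it, with bases, as a function of this block modulo $2$.

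Let $\iota$ be the inclusion of $U$, and put $T=\iota(\iota^*H\iota)^{-1}\iota^*$. Let $\Pi$ be the restriction of $1-TH$ to $R^\Sigma\oplus U'\oplus R^t$. Its image is $U^\perp$, and it preserves the $\Sigma$-coordinates. Hence $H':=\Pi^*H\Pi$ has the required kernels. It is the restriction of the form $H-HTH$.

Let $\pi_i\in\bar R^{s+b+t}$ be the rows of $\Pi\mod2$, and $\pi_i^0\in\bar R^{s+b}$ the rows of its first $s+b$ columns. Since $\Pi$ is split injective, the entries of the vectors $\pi$ and $\pi^0$ generate these free left modules. Also $\pi^0_i=0$ for $i>m$, and $(H\pi)_i=0$ for $i\in[1,m]\setminus I$. By (G1) we may assume that $\pi$ and $\pi^0$ are generic. Thus {\em every} row vector occurs at least $K$ times in each of the two ranges.

{\em The first digit.} Fix all variables except the uniform matrix $a=(a_{ij})_{i\le m<j\le r}$. Modulo $2$, the matrices $Q$, $T$ and the rows $\pi_i^0$ are then fixed. Moreover, $B$ is $\sum_{i\le m}(\pi_i^0)^*(a_{ij})_j$ plus a constant, and $C$ is $a^\RT Ta$ plus an affine function of $a$.

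Let $\psi$ be a non-zero $\BF_2$-linear form in $(B,C)\mod2$. If it involves only $B$, it is unbiased, because the $\pi_i^0$ take every value.

Otherwise $\psi$ is a quadratic polynomial in $a$, with polar form $\psi(P+P^*)$, where $P=a^\RT Ta'$. By \eqref{herm}, the matrix of this polar form has a block $\phi(T)=(\phi(T_{ij}))_{i,j\le m}$, for some non-zero $\phi\in D:=\Hom(\bar R,\BF_2)$. Make $D$ a left module by $(x\phi)(y)=\phi(yx)$.

Let $u\in\BF_2^m$ lie in the kernel of $\phi(T)$, and put $v=(Tu)\phi\in D^{s+m}$. All entries of $v$ vanish at $1\in\bar R$. No non-zero submodule of $D$ has this property, so $v$ is zero or non-generic. Also $(Hv)_i=u_i\phi$ for $i\in[1,m]\setminus I$, so $v$ determines $u$ outside $I$. By (G2), the kernel has at most $2^{\#I}(1+2^me^{-\varepsilon r})$ elements.

Hence the rank of the polar form tends to infinity, and the bias of $\psi$ tends to zero. So $(B,C)\mod2$ is uniform given $Q\mod2$, up to $o(1)$.

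{\em The other digits.} Let $1\le k<K$. Let $f$ be the low function on $\CB$ which lists:
\begin{itemize}
\item all $z_i$, the $a_{ij}$ with $i\neq j$, and all $\chi_{p_i^*}(\sigma_{p_i})$, $u_{p_i}\mod2^{k+1}$ and $\rho(\sigma_{p_i})\mod2^{k+2}$;
\item modulo $2^{k+1}$, the matrix of $\res$ in the original basis, and the $\rho_n(\partial\sigma_{p_i}/\partial\tau_v)$ for $v\in\Sigma\cup\{p_i\}$;
\item modulo $2^k$, all $L_{ij}$.
\end{itemize}
These are of types (L1), (L2) and (L3) respectively.

Take a fibre $\CF\subset\fX$ on which $H'$ is defined and $\pi$ is generic; these conditions depend only on $f$. Use a superscript $\circ$ for values at a base point of $\CF$. Write $L_{ij}=L_{ij}^\circ+2^k\Theta_{ij}$ for $i\neq j$ in $[1,r]$, and let the other entries of $\Theta$ be zero.

By \eqref{y} and \eqref{isotropy}, we have $X\equiv X^\circ$ and $Y\equiv Y^\circ+2^k\Theta$ modulo $2^{k+1}$. Since $\Theta X^{-1}\equiv\Theta\mod2$, formula \eqref{YX} gives
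$$H\equiv H^\circ+2^k\Theta,\qquad H'\equiv H'^\circ+2^k\sum_{i\neq j}\pi_i^*\Theta_{ij}\pi_j\mod2^{k+1}.$$

Let $\psi$ be a non-zero linear form on $\Herm_{s+b+t}(R)/2$, extended to all matrices over $\bar R$. By \eqref{herm} there are row vectors $x,y$ with $\psi(x^*y+y^*x)=1$. Exchanging them if necessary, we have $\psi(x^*y)=1$ and $\psi(y^*x)=0$. By genericity, we can choose indices in the ranges of Proposition \ref{key} with
$$\pi_\alpha=x,\qquad\pi_\beta=y,\qquad\pi_i=0\quad(i\in I_0).$$
Extend the character $2^k\theta\mapsto\frac12\psi(\pi_i^*\theta\pi_j)$ of $2^kR/2^{k+1}R$ to a character $\psi_{ij}$ of $R/2^{k+1}R$. Proposition \ref{key} applies, and gives
$$\sum_{n\in\CF}(-1)^{\psi((H'-H'^\circ)/2^k)}\ll\exp(-\lambda^3)\#\CB.$$
There are $\exp(O(\lambda^2))$ fibres and boundedly many $\psi$. So, up to $o(1)$, the matrix $H'\mod2^{k+1}$ is a uniform Hermitian lift of $H'\mod2^k$.
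\end{proof}

\subsection{Passage to the limit}

Let $\mu_\nu$ be the distribution of the tuple $(\CK_M(H))_M$ for Haar random $H\in\Herm_{s+\nu}(R)$.

\begin{thm}\label{torsion}
The $\mu_\nu$ converge in total variation to a probability distribution $\mu$. For every $K$, the tuple $(\Sel(M_n)[2^K])_M$, $n\in\fX$, has a limit distribution, namely that of the $2^K$-torsion under $\mu$.
\end{thm}

\begin{proof}
Let $q_\nu$ be the probability that a Haar random element of $\Herm_\nu(R)$ is invertible. By the description of $R/J$, it is a fixed finite product of factors $\prod_{i\le\nu}(1-2^{-i})$ and $\prod_{i\le\nu}(1-2^{1-2i})$. So it decreases to some $q_\infty>0$.

Let $\mu_j'$ be the part of $\mu_j$ coming from matrices for which none of the blocks on $[1,i]$, $1\le i\le j$, is invertible. The Schur complement of an invertible block is again Haar random. Splitting according to the largest invertible block, we get $\mu_\nu=\sum_{j\le\nu}q_{\nu-j}\mu_j'$. The total mass of all the $\mu_j'$ is thus at most $1/q_\infty$, and $\mu_\nu\to q_\infty\sum_j\mu_j'$ by dominated convergence.

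Now work modulo $2^K$, with $Q$ fixed and $B,C$ uniform. Transform $H'$ by $\smat10P1$, where $P$ is a uniform $t\times(s+b)$ matrix. This preserves the $\CK_M(H')[2^K]$, and the new blocks are
$$B_1=B+P^*C,\qquad Q_1=Q+B_1P+P^*B_1^*-P^*CP,\qquad C.$$
Here $B_1,C,P$ are uniform and independent. Let $\psi$ be a non-trivial character of $\Herm_{s+b}(R)/2^K$. Expanding the square and averaging over $B_1$ gives
$$\BE_{B_1,C}\big|\BE_P\,\psi(Q_1)\big|^2\le2^{-t}.$$
Indeed, by \eqref{herm}, a pair $P,P'$ contributes only if each of the $t$ rows of $P-P'$ lies in a fixed proper subgroup.

So the transformed matrix is within $O_{b,K}(2^{-t/2})$ of uniform. By Proposition \ref{schur}, on every good box the distribution of $(\Sel(M_n)[2^K])_M$ is within $O(2^{-b})+O_{b,K}(2^{-t/2})+o(1)$ of the one given by $\mu_{b+t}$. Sum over the good boxes, and let $N$, $t$, $b$ tend to infinity in this order.
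\end{proof}

\section{Markov chains and joint distribution}
\label{s:markov}

In this section $H\in\Herm_\nu(R)$ is Haar random, and $\nu\to\infty$.

\subsection{The higher ranks}

\begin{prop}\label{markov}
Suppose that $2^k\CO\subset R$, where $k\geq1$. Given $H$ modulo $2^k\CO$, the numbers $\rk_{k+1}\CK_M(H)$ are independent. Their distributions are $P^\Alt(\,\cdot\mid\rk_k\CK_M(H))$ for elliptic curves and $P^\Mat(\,\cdot\mid\rk_k\CK_M(H))$ for class groups.
\end{prop}

\begin{proof}
For a square matrix $A$ over $\BZ_2$, let $V_k$ and $V_k'$ be the reductions modulo $2$ of its right and left kernels modulo $2^k$. By the theory of elementary divisors, their dimension is $\rk_k$ of the kernel of $A$ over $\BD$. Moreover, the pairing $2^{-k}x'^\RT Ax\mod2$ on $V_k'\times V_k$ has right kernel $V_{k+1}$. Adding $2^k\Theta$ to $A$ adds the restriction of $\Theta$ to this pairing.

By hypothesis, the distribution of $H$ is invariant under adding $2^k\Herm_\nu(\CO)$. This adds independent uniform matrices $2^k\Theta$ in the different factors.

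Let $M=\BD$, and let $Z\cong\BZ_2^s$ be the Tate module of $Z_M$. Then $\CK_M(H)$ is the kernel of the square matrix
$$Z\oplus\BZ_2^{\nu-s}\to\BZ_2^\nu,\qquad((\xi,\eta),v')\mapsto H(\xi,v')-(\eta,0).$$
The map to $v=(\xi,v')$ is injective on its kernel modulo $2$. So the pairing becomes uniform.

For an elliptic curve, the Weil pairing turns $H$ into an alternating matrix of size $2\nu$. Use dual coordinates for $\xi$ and $\eta$. Choose a set $I$ of coordinates onto which the $\xi$-projection of $Z/2Z$ maps bijectively, and let $I'$ be its complement among the $2s$ coordinates. By Proposition \ref{matrix}(iii), $Z$ is given by $(\eta_I,\xi_{I'})=P(\xi_I,\eta_{I'})$ with $P=\smat{P_{11}}{P_{12}}{P_{21}}{P_{22}}$ alternating.

Take $\eta_{I'}$ as an extra unknown. Then $\CK_M(H)$ is the kernel of the alternating matrix
$$\matrixx H000+\begin{pmatrix}-P_{11}&0&0&-P_{12}\\0&0&0&-1\\0&0&0&0\\-P_{21}&1&0&-P_{22}\end{pmatrix}$$
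in the unknowns $(\xi_I,\xi_{I'},v',\eta_{I'})$. Again the map to $v$ is injective on the kernel modulo $2$. So the pairing becomes a uniform alternating form.
\end{proof}

Let $E_1$ be one of the curves. Take a basis $t_1,t_2$ of $T_2E_1$ consisting of eigenvectors of $e$. The image of $R$ in $\End(T_2E_1)$ contains the diagonal matrices, so it equals
\begin{equation}\label{eichler}
\matrixx{\BZ_2}{2^a\BZ_2}{2^{a'}\BZ_2}{\BZ_2},\qquad\text{where we may assume }a\le a'.
\end{equation}
Some isogenous curve has a rational cyclic subgroup of order $2^{a+a'+2}$. As $X_0(32)(\BQ)$ consists of cusps, $a+a'\le2$. A rational cyclic subgroup of $E_1$ of order $8$ is stable under $\sigma_\infty$, so it has a generator congruent to $t_1$ or $t_2$ modulo $4$. It follows that one exists if and only if $(a,a')=(0,2)$.

\begin{proof}[Proof of Theorem B]
Apply Proposition \ref{markov} to the image of $R$ in each factor of $\CO$ separately. This image is \eqref{eichler} or $\BZ_2\times\BZ_2$. It follows that, $\mu$-almost surely, $\rk_K$ is eventually $0$ for the class groups and at most $1$ for the curves.

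For a curve, the parity of $\rk_k$ is independent of $k$. This holds in the model because the matrix above is alternating, and for Selmer groups because the Cassels-Tate pairing is alternating. So each tuple in the support of $\mu$ is recognized by its $2^K$-torsion, for some $K$. By Theorem \ref{torsion}, it occurs with the density given by $\mu$. These densities sum to $1$, so all other tuples have density $0$.
\end{proof}

\subsection{The first rank}

For $B\in M_\nu(\BF_2)$ and a subspace $\Lambda\subset\BF_2^{2s}$, let $K(B,\Lambda)\subset\BF_2^\nu$ be defined as in \eqref{kernel}.

\begin{lem}\label{columns}
Let $B$ be uniform. Up to distance $O(2^{-\nu})$, the numbers $\dim K(B,\Lambda)$, for all $\Lambda$ jointly, are distributed as the dimensions of the kernels of one uniform linear map $\BF_2^{2s}\oplus\BF_2^{\nu-s}\to\BF_2^\nu$ on the subspaces $\Lambda\oplus\BF_2^{\nu-s}$.
\end{lem}

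\begin{proof}
They are the dimensions of these kernels for the map $(\xi,\eta,v')\mapsto B(\xi,v')+(\eta,0)$. Compose it with a uniform automorphism of $\BF_2^\nu$. The result is uniform, subject only to the $s$ columns for $\eta$ being independent.
\end{proof}

In the basis $t_1,t_2$, the matrix $H$ acts on $(T_2E_1)^\nu$ as $\smat{B^\RT}CAB$, with $A$ and $C$ alternating.

\begin{lem}\label{first rank}
Let $M=E_1[2^\infty]$ and $a'\geq1$. Let $\Lambda$ be the image of $Z_M[2]$ in $(E_1[2]/\BF_2t_1)^{2s}$, and $\Lambda'$ its intersection with $(\BF_2t_1)^{2s}$. Then
$$\dim K(B,\Lambda)-\dim K(B^\RT,\Lambda')=\dim\Lambda-s=s-\dim\Lambda',$$
and there is a fixed alternating form $C'$ on $\Lambda$ such that
$$\rk_1\CK_M(H)=\dim K(B^\RT,\Lambda')+\corank\big((C+C')|_{K(B,\Lambda)}\big).$$
\end{lem}

\begin{proof}
The group $\CK_M(H)[2]$ is the intersection of two maximal isotropic subspaces of $E_1[2]^\nu\oplus E_1[2]^\nu$, namely the graph of $H$ and $Z_M[2]\oplus E_1[2]^{\nu-s}$. The $t_1$- and $t_2$-components split this quadratic space as $V^\vee\oplus V$.

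A maximal isotropic subspace has the form $\{(x',x):x\in V_i,\ x'|_{V_i}=C_i(x,\cdot)\}$, with $V_i\subset V$ and $C_i$ an alternating form on $V_i$. The intersection of two of them is an extension of the radical of $C_1+C_2$ on $V_1\cap V_2$ by $(V_1+V_2)^\perp$.

Here $A\equiv0\mod2$, so $V_1$ is the graph of $B$ and $C_1=C$. Also $V_2=\Lambda\oplus\BF_2^{\nu-s}$. Thus $V_1\cap V_2\cong K(B,\Lambda)$ and $(V_1+V_2)^\perp\cong K(B^\RT,\Lambda')$, which gives both formulas.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem B to $E=E^{(1)}$, $E^{(-1)}$ and $d_1=-1$, with $\Sigma=\{2,3,\infty\}$. The given residue class is a union of $\Sigma$-equivalence classes, and we treat each of them.

By Lemma \ref{tiling order}, $2\CO\subset R$. So Proposition \ref{markov} applies for all $k\geq1$. The three matrices of Theorem A have the same transition probabilities, because they are independent Haar random lifts of their reductions. It remains to compare the joint distributions of $\rk_1$.

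By the same lemma, $H$ modulo $2\CO$ consists of three independent uniform matrices over $\BF_2$: a square matrix $B$ and alternating matrices $C_+,C_-$. On the $2$-torsion of the three modules it acts as
$$\matrixx{B^\RT}{C_+}0B,\qquad\matrixx B{C_-}0{B^\RT},\qquad B.$$
The three occurrences of $B$ belong to the same simple $R$-module. The $2s$-th power of this module is $\bigoplus_{v\in\Sigma}\BQ_v^\times/(\BQ_v^\times)^2$, and the three local conditions in it are the subspaces $\Lambda^+,\Lambda^-,\Lambda^0$ of Lemma \ref{local}.

At each place these subspaces are nested, so there is a basis adapted to all three. Take $k=\nu$. By the tables in Lemma \ref{local}, the basis can be numbered so that $\Lambda^\bullet\oplus\BF_2^{\nu-3}$ has the coordinates $J^\bullet$. By Lemma \ref{columns}, the numbers $m^\bullet:=\dim K(B,\Lambda^\bullet)$ are in the limit jointly distributed as the dimensions of the right kernels of the $B^\bullet\mod2$.

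Put $u^\pm=\#J^\pm-k$. By Lemma \ref{first rank}, the three first ranks are
$$m^0,\qquad m^+-u^++j^+,\qquad m^-+j^-.$$
Given $B$, the numbers $j^\pm$ are independent, with distributions $P^\Alt(\,\cdot\mid m^+)$ and $P^\Alt(\,\cdot\mid m^--u^-)$.

The coranks modulo $2$ of the matrices in Theorem A have the same description. For the second matrix, add the dimension of the left kernel of $B^+$ to the corank of $C^+$ on the right kernel. For the third, add the dimension of the right kernel of $B^-$ to the corank of $C^-$ on the left kernel.
\end{proof}

\begin{proof}[Proof of Theorem C]
By \eqref{eichler}, $4\CO\subset R$ always, and $2\CO\subset R$ if there is no rational cyclic subgroup of order $8$. So Proposition \ref{markov} gives the positive assertions.

Let $(a,a')=(0,2)$. Then $B$ and $C$ are independent and Haar random, and $A\equiv0\mod4$. We use the standard bound $P^\Alt(j\mid m)\ll2^{-j(j-1)/2}$.

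By Lemmas \ref{columns} and \ref{first rank}, $\rk_1=m+j'$. Here the value $m$ has probability at most $2^{-m^2+O(m)}$, and $j'$ is the corank of a uniform alternating matrix of size $m+O(1)$. The equality $\rk_1=j$ forces $m\geq j/2-O(1)$, so $\BP(\rk_1\geq j)\le2^{-3j^2/8+O(j)}$. If the first transition were $P^\Alt$, we would get
$$\BP(\rk_2\geq j)\le2^{-7j^2/8+O(j)}.$$

On the other hand, with probability $\gg2^{-2m^2}$ the kernel of $B\mod4$ is $(\BZ/4\BZ)^m$. With further probability $2^{-m(m-1)}$, the form $C$ vanishes on this kernel. Then $H\mod4$ has kernel $(\BZ/4\BZ)^{2m}$. Imposing $v_\Sigma=0$ shows that $\rk_2\CK_M(H)\geq2m-2s$. So $\BP(\rk_2\geq j)\geq2^{-3j^2/4-O(j)}$, a contradiction for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Take no curves. Modulo $2\CO$, the coordinates of $\gamma$ are the additive characters attached to the $\pm d_j$. These are distinct, because the $d_j$ are distinct and have the same sign. So $R$ surjects onto $\CO/2\CO$, and $R=\CO$. The components of $H$ are therefore independent. By Lemma \ref{columns} and Proposition \ref{markov}, each $\CK_M(H)$ has in the limit the distribution of the kernel of a large Haar random square matrix. This is the Cohen-Lenstra distribution.
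\end{proof}

\begin{cor}\label{orders}
For $n\equiv3\mod24$, the three groups are finite outside a set of density zero. Write $\#\Gamma^0(n)=2^{a^0}$ and $\#\Gamma^\pm(n)=4^{a^\pm}$. The density of $(a^0,a^+,a^-)=(a,b,c)$ is the coefficient of $X^aY^bZ^c$ in
$$\delta\sum_{m\geq0}2^{-m^2}\prod_{i=1}^m\frac{X}{(1-2^{-i})(1-2^{-i}X)}\cdot f_m(Y)f_m(Z),$$
where
$$f_m(Y):=\sum_{m/2\le d\le m}P^\Alt(2d-m\mid m)\prod_{i=1}^d\frac{(1-2^{1-2i})Y}{1-2^{1-2i}Y}.$$
In particular, each of $a^\pm$ equals $0,1,2$ with density $\delta$, $\frac{10}9\delta$, $\frac{1336}{2025}\delta$ respectively.
\end{cor}

\begin{proof}
Here $m^0=m^+=m^-$, and the common value $m$ has probability $\delta2^{-m^2}\prod_{i\le m}(1-2^{-i})^{-2}$. Given the first ranks, the groups are kernels of twice a Haar random square or alternating matrix of that size, independently.

The valuation of a Haar random vector in $\BZ_2^i$ has generating function $(1-2^{-i})/(1-2^{-i}X)$. Reduce the first row of the matrix and use induction. The determinant in size $m$ gives these factors for $i=1,\dots,m$. The Pfaffian in size $2d$ gives them for $i=1,3,\dots,2d-1$.
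\end{proof}

\begin{remark}\label{ternary}
For $n\equiv3\mod24$, \cite[Theorem 2.8]{FLPT} expresses the analytic Sha of $E^{(\pm n)}$ as $4^{-l}r_Q(n/3)^2$. Here $l$ is the number of prime factors of $n/3$, and $r_Q$ is the difference of ternary representation numbers in \cite[Theorem A(4)]{FLPT}. The preprint \cite{OA} asserts that a finite $\Gamma^\pm(n)$ forces the analytic Sha to be non-zero, with $2$-part $\#\Gamma^\pm(n)$. Granting this, $\ord_2r_Q(n/3)-l=a^\pm$ for almost all $n$, and Corollary \ref{orders} gives the joint distribution of these two valuations. Condition (4) of \cite[Theorem A]{FLPT} is the case $a^\pm=0$.
\end{remark}

\appendix

\section{Some facts on the tiling number curves}

Let $E:y^2=x(x-1)(x+3)$. Let $t_1,t_2$ be a basis of $T_2E=T_2E^{(-1)}$ in which $\rho_E(\sigma_\infty)$ is diagonal with entries $1,-1$. Write $e_{ij}$ for the matrix units.

\begin{lem}\label{tiling order}
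For the data $E$, $E^{(-1)}$, $d_1=-1$, the order $R$ contains $2\CO$. The quotient $R/2\CO$ has the basis
$$e=(e_{22},e_{11},(1,0)),\qquad e^*,\qquad(e_{12},0,0),\qquad(0,e_{12},0).$$
\end{lem}

\begin{proof}
The rational point $(-1,2)$ has order $4$, and its double is $(1,0)$. It is fixed by $\sigma_\infty$, so it differs from $t_1\mod4$ by a $2$-torsion point. Hence $t_1\mod4$ is rational, and
$$\rho_E=\matrixx{\alpha}{2\beta}{4\beta'}{\alpha'},\qquad\alpha\equiv1,\quad\alpha'\equiv\kappa\mod4.$$
The lattice spanned by $t_1/2$ and $t_2$ belongs to $E'=E/\langle(1,0)\rangle:y^2=x(x-1)(x-9)$. Over $\BQ(i)$, the characters $\beta$ and $\beta'$ modulo $2$ cut out $\BQ(E[4])=\BQ(i,\sqrt3)$ and $\BQ(E'[4])=\BQ(i,\sqrt2)$. So they are independent.

For $g$ fixing $i$ we have
$$e^*\gamma(g)e=(\beta e_{12},2\beta'e_{21},0),\qquad e\gamma(g)e^*=(2\beta'e_{21},\beta e_{12},0).$$
By Nakayama's lemma, $R$ contains $e_{12}$ and $2e_{21}$ in each matrix factor separately. These, their products, and $2e,2e^*$ span a module containing $2\CO$. Conversely, the four listed elements span a ring modulo $2\CO$. It contains $\gamma(\sigma_\infty)$ and the $\gamma(g)$ with $g$ fixing $i$, hence all $\gamma(g)$.
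\end{proof}

Write $E^{(m)}$ as $y^2=X(X+m)(X+4m)$, so that $t_1\mod2$ is the point $X=0$. The Kummer map followed by $E[2]\to E[2]/\BF_2t_1$ sends a point with $X\neq0$ to the class of $X$. Let $\Lambda_v(m)\subset\BQ_v^\times/(\BQ_v^\times)^2$ be its image. By local duality, the Kummer image meets $H^1(\BQ_v,\BF_2t_1)$ in the orthogonal complement $\Lambda_v(m)^\perp$ for the Hilbert symbol.

For $n>0$ put $\Lambda_v^+=\Lambda_v(n)$ and $\Lambda_v^-=\Lambda_v(-n)^\perp$. Let $\Lambda_v^0$ be the component at $v$ of $Z_M[2]$ for the class group. It is generated by $-n$ if $v$ does not split in $\BQ(\sqrt{-n})$, and by the unramified class if it does. Put $\Lambda^\bullet=\bigoplus_{v\in\Sigma}\Lambda_v^\bullet$.

\begin{lem}\label{local}
At $\infty$ all three subspaces are $\langle-1\rangle$. At $2$ and at $3$ they are as follows.
$$\begin{array}{|c|ccccc|}\hline
n\bmod8&1&3&5&7&2,6\\\hline
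\Lambda_2^0&\langle-1\rangle&\langle5\rangle&\langle3\rangle&\langle5\rangle&\langle-n\rangle\\
\Lambda_2^+&\text{all}&\langle5\rangle&\langle-1,5\rangle&\langle5\rangle&\langle-n,1-n\rangle\\
\Lambda_2^-&\langle-1,5\rangle&\langle5\rangle&\langle-1,5\rangle&1&\langle-n\rangle\\\hline
\end{array}\qquad
\begin{array}{|c|ccc|}\hline
n\bmod3&0&1&2\\\hline
\Lambda_3^0&\langle-n\rangle&\langle-1\rangle&\langle-1\rangle\\
\Lambda_3^+&\langle-n\rangle&\langle-1\rangle&1\\
\Lambda_3^-&\langle-n\rangle&\text{all}&\langle-1\rangle\\\hline
\end{array}$$
\end{lem}

\begin{proof}
Write $\sim$ for equality modulo squares, and put $X=mt$. The Kummer map is locally constant, so $\Lambda_v(m)$ consists of the classes $mt$ with $t(t+1)(t+4)\sim m$.

Over $\BR$, the value $X$ can be negative if and only if $m>0$. Over $\BQ_3$, the product $(t+1)(t+4)$ is a square unless $t\equiv-1\mod3$. The values of $t$ near $-1$ give every class of $m$, so $\Lambda_3(m)=\langle-m\rangle$.

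Over $\BQ_2$, the substitution $t\mapsto4/t$ preserves the classes of $m$ and $X$, so we may assume $\ord_2t\le1$. Direct calculation gives the table below, in which every listed class of $m$ occurs.
$$\begin{array}{|c|ccccccc|}\hline
t&\ord\le-3&\ord=-2&\ord=-1&1\bmod4&3\bmod8&7\bmod8&\ord=1\\\hline
m&\text{any}&\text{odd}&\text{even}&\text{even}&\text{odd}&\text{any}&1\bmod8\\
X&1&5&1-m&-m(1-m)&-5m&-m&t\\\hline
\end{array}$$
Hence $\Lambda_2(m)$ is everything for $m\equiv1\mod8$, is $\langle5,-m\rangle$ for the other odd $m$, and is $\langle-m,1-m\rangle=\langle m\rangle^\perp$ for even $m$. Taking $m=\pm n$ gives the result.
\end{proof}

\end{document}
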